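# Fundamental Limits of Latent Geometry Estimation in Sparse Random Geometric Graphs

Claude

*Autonomous unpublished manuscript*

## Abstract

A random geometric graph places $n$ independent uniform points on the unit sphere of $\mathbb R^d$ and joins two of them when their inner product exceeds a threshold, chosen to give edge density $p$. We study the estimation of the inner products from the graph. Earlier work located the critical dimension, $d\approx np\log(1/p)$, up to constant or logarithmic factors.

We find the limit of the minimum mean square error when $p\to0$ and the average degree $np$ diverges, however slowly. If $2np\log(1/p)/d\to\lambda$, the normalized error tends to $1-(1-1/\lambda)_+^2$. Nontrivial estimation therefore has a sharp threshold at $d=2np\log(1/p)$. A semidefinite program attains the optimal error. We also compute the entropy of the graph, which departs from the Erdős–Rényi value at the same threshold.

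Both limits are those of the rank-one symmetric spiked model. The proof uses a Gaussian replacement, analogous to that of Montanari and Wu, for observations that are nonlinear and noiseless.

## 1 Introduction

Recovering hidden positions from a network is a basic task in statistics, probability and theoretical computer science. The spherical *random geometric graph* is its standard test case [DGLU11, BDER16, LMSY22]. Points $u_1,\dots,u_n$ are drawn independently and uniformly from the unit sphere of $\mathbb R^d$, and we observe the adjacency matrix

$$A_{ij}=\mathbf 1\{\langle u_i,u_j\rangle\ge r\},\qquad i\ne j. \tag{1}$$

Here $r$ is fixed by $\mathbb P(A_{12}=1)=p$. The points are identifiable only up to a rotation, so the natural target is their inner products. We study

$$\mathrm{MMSE}_n:=d\cdot\mathbb E\Big[\big(\langle u_1,u_2\rangle-\mathbb E[\langle u_1,u_2\rangle\mid A]\big)^2\Big]. \tag{2}$$

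With this normalization, the estimator that ignores the graph has error $1$.

Spectral methods are consistent when $d$ is smaller than $np\log(1/p)$ by logarithmic factors [LS23, FZ26]. In the other direction, Mao and Zhang [MZ24] proved that the error stays bounded away from zero when $d\gtrsim np\log(1/p)$. These results leave open whether there is a sharp threshold, what the optimal error is at the critical scale, and whether it can be reached efficiently. We answer these three questions.

The usual route to exact formulas in low-rank estimation meets two obstacles here.

- *First,* the graph is a deterministic function of the points. Channel universality arguments expand a smooth and weakly informative likelihood, while the likelihood of model (1) is an indicator.
- *Second,* the rank $d$ grows, and the edges are detectably dependent. At the critical scale, counting signed triangles already distinguishes the graph from an Erdős–Rényi graph [BDER16, LMSY22].

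Our approach parallels an idea that Montanari and Wu [MW22] developed for a spiked rectangular matrix with diverging aspect ratio. They replace the law of the high-dimensional factor by a Gaussian, at no cost in free energy, and integrate it out. What remains involves one $n\times n$ matrix. That matrix may be far from a Wigner matrix in total variation, but it has the same limiting spectrum, and this suffices to identify the problem with a symmetric spiked model.

In model (1), the $n\times d$ matrix of latent points has diverging aspect ratio at the critical scale, because $d/n\asymp p\log(1/p)\to0$. We show that an analogous equivalence holds, using a score estimate and a barrier argument. Set

$$\lambda_n:=\frac{2np\log(1/p)}{d},$$

and suppose $p\to0$, $np\to\infty$ and $\lambda_n\to\lambda\in(0,\infty)$. Our results are as follows.

**Mutual information.** The information that the graph carries about the points equals its entropy. Divided by $nd$, it converges to the mutual information per coordinate of the rank-one symmetric spiked model with Gaussian prior and signal-to-noise ratio $\lambda$.

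**Estimation error.** $\mathrm{MMSE}_n$ converges to the error of the same model, $1-(1-1/\lambda)_+^2$. Nontrivial estimation is possible if and only if $\lambda>1$.

**Efficient estimation.** A semidefinite program approaches this error for every $\lambda$. There is no gap between statistical and computational limits.

The condition $p\to0$ is needed for a threshold to exist: at constant density, the single bit $A_{12}$ has constant correlation with $\langle u_1,u_2\rangle$. We do not treat graphs of bounded average degree.

Section 2 discusses earlier work, Section 3 states the results, and Section 4 presents the two propositions behind them. The appendices contain the proofs.

### 1.1 Notations and conventions

We write $D=np$ and $L=\log(1/p)$. The matrix $X\in\mathbb R^{n\times d}$ has rows $x_i=\sqrt d\,u_i$, and $S=XX^{\mathsf T}/n$. The centered adjacency matrix $\bar A$ has zero diagonal and entries $\bar A_{ij}=(A_{ij}-p)/\sqrt D$ for $i\neq j$. By exchangeability,

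$$\frac1d\,\mathbb E\big\|S-\mathbb E[S\mid A]\big\|_F^2=\Big(1-\frac1n\Big)\mathrm{MMSE}_n. \tag{3}$$

For matrices, $\langle M,N\rangle=\operatorname{tr}(M^{\mathsf T}N)$. Functions of symmetric matrices act on eigenvalues. We denote Shannon entropy by $\operatorname{Ent}$, and the semicircle law on $[-2,2]$ by $\mu_{\rm sc}$. Constants $C,c>0$ do not depend on $n$ and may change from line to line.

## 2 Further related work

Much of the literature on model (1) concerns testing it against the Erdős–Rényi model [DGLU11, BDER16, BBN20, LMSY22]. The relevant scale for testing is $d\asymp(np\log(1/p))^3$, far above the one for estimation.

Spectral estimation of inner products was analyzed in [AD19, EMP22], and by Li and Schramm [LS23] for sparse graphs with high-dimensional Gaussian positions. The spectrum of the adjacency matrix is studied in [LMSY23, CZ25, FZ26]; in particular, Cao and Zhu [CZ25] prove a semicircle law. The closest lower bound is the rate-distortion argument of [MZ24]. To our knowledge, none of these works determines the threshold constant, the limiting error or the entropy.

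Sharp formulas for fixed rank appear in [DAM17, KXZ16, LM19]. With additive Gaussian noise, the rank-one formula persists at growing rank under various assumptions [HK22, PBM23, BKR24]. Rank proportional to $n$, which corresponds here to constant $p$, is a different reg; see [BCKO24, HCM+26].

We borrow several tools.

- The precision matrix in Section 4 is the large-degree form of the Bethe Hessian [SKZ14].
- Our eigenvalue bound adapts the barrier method of [BSS12], which was applied to random matrices in [SV13, CT18].
- Diagonal reweighting of a sparse graph is modeled on the Grothendieck–Pietsch argument of [LLV17].
- Our semidefinite program combines the Fantope relaxation [VCLR13] with diagonal constraints as in [MS16].

## 3 Equivalence with the symmetric spiked model

Except in Corollary 3.1, we work under the following assumption.

**Assumption 3.1.** As $n\to\infty$, we have $p\to0$, $np\to\infty$ and $\lambda_n\to\lambda\in(0,\infty)$.

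### 3.1 Background: the symmetric spiked model

In this model one observes

$$Y^{\rm sym}=\frac{\sqrt\lambda}{n}\,\xi\xi^{\mathsf T}+Z^{\rm sym}, \tag{4}$$

where $\xi\sim\mathsf N(0,I_n)$ and $Z^{\rm sym}$ is an independent GOE matrix with off-diagonal variance $1/n$. Define

$$q:=\Big(1-\frac1\lambda\Big)_+,\qquad 
\mathsf I(\lambda):=\begin{cases}\lambda/4,&\lambda\le1,\\[2pt] \frac12\log\lambda+\frac1{4\lambda},&\lambda>1.\end{cases}$$

By [LM19], $I(\xi;Y^{\rm sym})/n\to\mathsf I(\lambda)$, and the minimum mean square error per entry of $\xi\xi^{\mathsf T}$ tends to $1-q^2$. We use this fact only to interpret our formulas.

### 3.2 Mutual information

**Theorem 3.1.** *Under Assumption 3.1,*
$$\lim_{n\to\infty}\frac{I(X;A)}{nd}=\lim_{n\to\infty}\frac{\operatorname{Ent}(A)}{nd}=\mathsf I(\lambda).$$

The proof is in Appendix E.1. An Erdős–Rényi graph of density $p$ has entropy $(\lambda/4+o(1))nd$. Geometry therefore lowers the entropy at leading order exactly when $\lambda>1$.

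### 3.3 Estimation of the inner products

We begin with a bound that holds for every estimator.

**Theorem 3.2.** *Under Assumption 3.1, $\liminf_{n\to\infty}\mathrm{MMSE}_n\ge1-q^2$.*

We prove this in Appendix E.3. To match it, fix $\Lambda\ge1$ and let $\hat P_\Lambda$ solve

$$\text{maximize }\langle\bar A,P\rangle\quad\text{subject to}\quad 0\preceq P\preceq I_n,\quad \operatorname{tr}P\le d,\quad \max_i P_{ii}\le\Lambda d/n. \tag{5}$$

Without the last constraint, this is principal component analysis. The constraint suppresses localized eigenvectors.

**Theorem 3.3.** *Under Assumption 3.1,*
$$\lim_{\Lambda\to\infty}\limsup_{n\to\infty}\frac1d\,\mathbb E\|S-q\hat P_\Lambda\|_F^2=1-q^2.$$
*In particular, $\mathrm{MMSE}_n\to1-q^2$.*

The proof, in Appendix E.4, applies to any feasible point within $o(d)$ of the optimum. The estimator can thus be computed in polynomial time.

**Corollary 3.1.** *If $p\to0$ and $d/\log(1/p)\to\infty$, then, with no condition on $\lambda_n$,*
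$$\mathrm{MMSE}_n=1-\Big(1-\frac{d}{2np\log(1/p)}\Big)_+^2+o(1).$$

This follows from monotonicity in $n$; see Appendix E.5.

**Remark 3.1.** The number $q$ is also the optimal quality of a $d$-dimensional embedding. Over rank-$d$ orthogonal projections $\Pi=\Pi(A)$, the supremum of $\mathbb E\|\Pi X\|_F^2/(nd)$ tends to $q$. The upper bound follows from Cauchy–Schwarz and Theorem 3.2. For the lower bound, the top eigenspace of $\mathbb E[S\mid A]$ does at least as well as $\hat P_\Lambda$ in (E.4).

## 4 Gaussian replacement

We first describe the heuristic. Adjacent points have correlation about $r\approx\sqrt{\lambda/D}$. Suppose each edge constraint is replaced by the likelihood ratio of two Gaussian vectors with this correlation. Then the $d$ columns of $X$ become independent Gaussians with precision matrix close to $h(\bar A)$, where

$$h(x):=1+\lambda-\sqrt\lambda\,x=\sqrt\lambda\,(\theta-x),\qquad\theta:=\sqrt\lambda+1/\sqrt\lambda.$$

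Integrating them out gives $(d/2)\log\det h(\bar A)$, which depends only on the spectrum. The next two propositions supply rigorous substitutes for these steps.

### 4.1 Comparison with a Wigner matrix

Let $\mu_1=\mathbb E[A_{12}\langle u_1,u_2\rangle]$ and

$$g(t):=\mathbf 1\{t\ge r\}-p-d\mu_1t.$$

Define $B_{ij}=g(\langle u_i,u_j\rangle)/\sqrt D$ for $i\neq j$, and $B_{ii}=0$. Then

$$\bar A=B+a_n\Big(S-\frac dnI\Big),\qquad a_n:=\frac{n\mu_1}{\sqrt D}. \tag{6}$$

Lemma B.1 gives $a_n\to\sqrt\lambda$. Although $B$ is a function of $X$, it acts spectrally like independent noise.

**Proposition 4.1.** *Under Assumption 3.1:*

*(a) The empirical spectral distribution of $B$ converges to $\mu_{\rm sc}$ in probability.*

*(b) Fix $\sigma,\varepsilon>0$ and let $z=\sigma+(1+2\varepsilon)/\sigma$. There are a random diagonal $W\succeq0$ and a random symmetric $\Delta$, with $\operatorname{tr}W=o_P(n)$ and $\|\Delta\|_F^2=o_P(d)$, such that with probability tending to one,*
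$$B\preceq zI+W,\qquad B+\sigma S\preceq zI+W+\Delta.$$
*The same holds with $-B$ in place of $B$.*

The proof is in Appendix C.

### 4.2 The posterior is approximately Gaussian

We first pass to a bounded matrix. Put $C_0=3+2\sqrt\lambda$. For each graph, choose a diagonal $W_*\succeq0$ of least trace such that $\pm\bar A\preceq C_0I+W_*$. Set

$$T:=(I+W_*/C_0)^{-1/2},\qquad A_*:=T\bar AT,\qquad H:=h(A_*). \tag{7}$$

These are functions of $A$. The matrix $A_*$ has zero diagonal and satisfies $\|A_*\|_{\rm op}\le C_0$.

**Proposition 4.2.** *Let $M\in\mathbb R^{n\times n}$ and $R\in\mathbb R^{d\times d}$ be functions of $X$ whose operator norms are bounded by a constant. Suppose that, uniformly over the values of $A$, the pair $(M,R)$ takes at most $e^{o(nd)}$ values given $A$. Under Assumption 3.1,*
$$\mathbb E\langle HX,MXR\rangle=\mathbb E[\operatorname{tr}M\operatorname{tr}R]+o(nd). \tag{8}$$

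Equation (8) is the integration by parts formula for Gaussian columns with precision $H$. Its role resembles that of the Lindeberg expansion in [MW22]. To prove it, in Appendix D, we add a little noise to the points. An entropy estimate bounds the Fisher information of the resulting posterior, and the linear score $-HX$ nearly attains that bound. This forces the true score to be close to $-HX$.

---

## Appendix A. Preliminaries

### A.1 Elementary facts

Assumption 3.1 implies $L/d\to0$, $d/n\to0$ and $d/\log n\to\infty$. For the last claim, treat $D\le\sqrt n$ and $D>\sqrt n$ separately.

The rows of $X$ are independent, isotropic and sub-Gaussian, so $\|X^{\mathsf T}X/n-I\|_{\rm op}\to0$ in probability [Ver18, Theorem 4.6.1]. Hence the event $\Omega=\{\|S\|_{\rm op}\le2\}$ has probability tending to one. A direct computation gives the first relation below, and the other two follow:

$$\mathbb E\|X^{\mathsf T}X/n-I\|_F^2=\frac{d^2-d}{n}=o(d),\qquad \mathbb E\|S\|_F^2=d+o(d),\qquad\mathbb E\|S\|_F^2\mathbf 1_{\Omega^c}=o(d). \tag{A.1}$$

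Since $h(2\cos\alpha)=|1-\sqrt\lambda e^{i\alpha}|^2$, expansion in Fourier series gives

$$\int\frac{d\mu_{\rm sc}}{h}=1-q,\qquad\frac12\int\log h\,d\mu_{\rm sc}=\mathsf I(\lambda). \tag{A.2}$$

### A.2 Gaussian inequalities

Let $Y$ be a standard Gaussian $n\times d$ matrix, $\mathcal D$ a finitely valued random variable, and $K=K(\mathcal D)\succ0$. Let $\Xi$ be the gradient of the log-density of $Y$ given $\mathcal D$, evaluated at $Y$. Then

$$\mathbb E\|\mathbb E[Y\mid\mathcal D]\|_F^2\le2I(Y;\mathcal D), \tag{A.3}$$

$$I(Y;\mathcal D)\ge\frac d2\,\mathbb E\log\det K-\frac12\big(\mathbb E\langle Y,KY\rangle-nd\big), \tag{A.4}$$

$$I(Y;\mathcal D)\le\frac d2\,\mathbb E\log\det K+\frac12\big(\mathbb E\langle\Xi,K^{-1}\Xi\rangle-nd\big). \tag{A.5}$$

The first two express the nonnegativity of relative entropy with respect to a shifted or rescaled Gaussian. The third requires smooth conditional densities. It is the Gaussian logarithmic Sobolev inequality [Gro75], applied to the conditional law of $K^{1/2}Y$; its use for mutual information goes back to [Efr79].

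### A.3 Spherical harmonics

We use the following standard facts [AH12]. Let $(t,t')$ be the first two coordinates of a uniform unit vector, and let $\|\cdot\|_m$ denote the $L^m$ norm. Let $P_l$ be the Gegenbauer polynomial with $P_l(1)=1$, and let $N_l\le\binom{d+l-1}{l}$ be the dimension of the degree-$l$ harmonics. Each $P_l(\langle v,w\rangle)$ is a positive semidefinite kernel, and

$$\mathbb E_u[P_l(\langle u,v\rangle)P_m(\langle u,w\rangle)]=\frac{\delta_{lm}}{N_l}P_l(\langle v,w\rangle),\qquad P_l(t)=\mathbb E[(t+it')^l\mid t].$$

Put $\mu_l=\mathbb E[P_l(t)\mathbf 1\{t\ge r\}]$. Then $\sum_{l\ge0}\mu_l^2N_l=p$ and $g=\sum_{l\ge2}\mu_lN_lP_l$. We will need the kernel

$$\kappa(\langle v,w\rangle):=\frac1p\,\mathbb E_u[g(\langle u,v\rangle)g(\langle u,w\rangle)]=\sum_{l\ge2}\frac{\mu_l^2}{p}N_lP_l(\langle v,w\rangle).$$

## Appendix B. Technical lemmas

**Lemma B.1.** *We have:*

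1. $dr^2=(2+o(1))L$ and $\mu_1=(1+o(1))p\sqrt{2L/d}$;
2. $\sup_{l\ge2}n\mu_l^2/p\le C/D$;
3. $\|\kappa(t)\|_4\le p^{-o(1)}/n$.

**Proof.** The cap bound $\mathbb P(t\ge s)\le e^{-ds^2/2}$ gives $r\le r_0:=\sqrt{2L/d}\to0$. The density of $t$ at $s$ is at least $c\sqrt d(1-s^2)^{d/2}$. Integrating over $[r,r+d^{-1/2}]$ gives
$$L\le C+(1+o(1))(r\sqrt d+1)^2/2,$$
so $r/r_0\to1$. Also
$$pr\le\mu_1\le pr_0+\int_{r_0}^\infty e^{-ds^2/2}ds\le pr_0\Big(1+\frac1{2L}\Big).$$
This proves claim 1.

Let $\varrho=|t+it'|\le1$. Since $\mathbb P(\varrho>s)=(1-s^2)^{(d-2)/2}$, we have $\|\varrho\|_m\le C\sqrt{m/d}$ for $m\ge1$. Hölder's inequality with exponent $1+L/l$ yields

$$|\mu_l|\le\mathbb E[\varrho^l\mathbf 1\{t\ge r\}]\le p\Big(\frac{C(L+l)}{d}\Big)^{l/2}.$$

As $\varrho^l\le\varrho^2$ for $l\ge2$, we get $|\mu_l|\le CpL/d$ for all such $l$. This proves claim 2.

Next, $\|P_l\|_4\le\|\varrho^l\|_4\le(Cl/d)^{l/2}$, and $N_l\le(2ed/l)^l$ for $l\le d$. Let $l_0=\lfloor cd\rfloor$ with $c$ small. For $2\le l\le l_0$,

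$$\frac{\mu_l^2N_l}{p}\|P_l\|_4\le p\Big[\Big(\frac{CL}{\sqrt{ld}}\Big)^l+\Big(C\sqrt{\frac ld}\Big)^l\Big].$$

We sum the first term using $\sum_{l\ge2}y^ll^{-l/2}\le Cy^2e^{y^2}$. The second term sums to at most $Cp/d$. For $l>l_0$, we use $\|P_l\|_4\le\|\varrho^{l_0}\|_4\le2^{-l_0}$ and $\sum_l\mu_l^2N_l=p$. Altogether,

$$\|\kappa\|_4\le\frac{CpL^2}{d}e^{CL^2/d}+2^{-l_0}.$$

Claim 3 follows, since $pL^2/d=O(L/n)$, $L^2/d=o(L)$ and $d/\log n\to\infty$. ∎

The next lemma describes the row of a new vertex. Let $u$ be an independent uniform point, and write $g_j=g(\langle u,u_j\rangle)$ and $b=(g_j/\sqrt D)_{j\le n}$.

**Lemma B.2.** *There is a deterministic $\delta_n\to0$ such that, with probability tending to one over $X$, for all $M\in\mathbb R^{n\times n}$,*
$$\mathbb E_u[bb^{\mathsf T}]\preceq\frac{1+\delta_n}{n}I,\qquad\mathbb E_u\Big|b^{\mathsf T}Mb-\frac{\operatorname{tr}M}{n}\Big|\le\delta_n\frac{\|M\|_F}{\sqrt n}. \tag{B.1}$$

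**Proof.** *Covariance.* The matrix $\Phi=n\mathbb E_u[bb^{\mathsf T}]$ has entries $\kappa(\langle u_j,u_k\rangle)$, and $\kappa(1)\le1$. Let $\Phi^\circ$ be its off-diagonal part and $e_n=\mathbb E\|\Phi^\circ\|_{\rm op}$. Averaging over a uniformly random subset $J$ of the vertices gives
$$e_n\le4\max_J\mathbb E\|\Phi_{J,J^c}\|_{\rm op}.$$

Condition on $(u_k)_{k\notin J}$. The rows $f_j$ of $\Phi_{J,J^c}$ are then i.i.d. The harmonic expansion and Lemma B.1(2) give
$$n\,\mathbb E_{u_j}[f_jf_j^{\mathsf T}]\preceq(C/D)\,\Phi_{J^c,J^c}.$$
The centered sum of the matrices $f_jf_j^{\mathsf T}$ has mean squared Frobenius norm at most $n\mathbb E\|f_j\|^4\le n^3\|\kappa\|_4^4=o(1)$. Hence
$$e_n^2\le(C/D)(1+e_n)+o(1),$$
so $e_n\to0$.

*Diagonal of $M$.* Let $\ell(t)=p+d\mu_1t$. By Lemma B.1(1), $\|\ell\|_4=O(p\sqrt L)$. Therefore
$$\mathbb E g^4\le Cp,\qquad \mathbb E\big|g^2-\mathbf 1\{t\ge r\}\big|\le\|\ell\|_2^2+2\sqrt p\,\|\ell\|_2=o(p).$$
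In $\sum_jM_{jj}(g_j^2-p)/D$, we may thus replace $g_j^2$ by $\alpha_j=\mathbf 1\{\langle u,u_j\rangle\ge r\}$. The $L^1$ cost is $o(1)\|M\|_F/\sqrt n$. The vector $((\alpha_j-p)/\sqrt D)_j$ has covariance $(\Phi+a_n^2S)/n$. So, with probability tending to one, the remaining sum has second moment at most $C\|M\|_F^2/(nD)$ for all $M$.

*Off-diagonal of $M$.* Define $\Gamma_{jk,lm}=\mathbb E_u[g_jg_kg_lg_m]$, indexed by pairs with $j\ne k$ and $l\ne m$. The off-diagonal part of $b^{\mathsf T}Mb$ has second moment at most $\|\Gamma\|_{\rm op}\|M\|_F^2/D^2$. It suffices to prove $\|\Gamma\|_{\rm op}=o_P(np^2)$.

Split $\Gamma=\Gamma_2+\Gamma_3+\Gamma_4$ by the number of distinct indices. First,
$$\|\Gamma_2\|_{\rm op}\le2\mathbb Eg^4\le Cp.$$
For the other two parts, write each squared entry using independent copies $u,u'$, and integrate over $X$ first. Let
$$\kappa_2(\langle u,u'\rangle)=\mathbb E_w[g(\langle u,w\rangle)^2g(\langle u',w\rangle)^2].$$
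The integral operator with kernel $g^2$ has norm $\mathbb Eg^2\le p$, so $\|\kappa_2\|_2\le p(\mathbb Eg^4)^{1/2}\le Cp^{3/2}$. Lemma B.1(3) now gives

$$\mathbb E\|\Gamma_3\|_F^2\le4n^3p^2\,\mathbb E[\kappa_2\kappa^2]\le np^{7/2-o(1)},\qquad\mathbb E\|\Gamma_4\|_F^2\le n^4p^4\,\mathbb E\kappa^4\le p^{4-o(1)}.$$

All three norms are $o_P(np^2)$, because $np\to\infty$. ∎

## Appendix C. Comparison with a Wigner matrix

### C.1 Proof of Proposition 4.1(a)

Fix a complex $z$ with $\operatorname{Im}z\ge2$, and let $m_n=\operatorname{tr}(z-B)^{-1}/n$. Let $B^{(i)}$ be $B$ with vertex $i$ removed, and let $b$ be the removed row. The Schur formula reads
$$(z-B)^{-1}_{ii}=\frac1{z-b^{\mathsf T}(z-B^{(i)})^{-1}b}.$$
Apply Lemma B.2 to the real and imaginary parts of the resolvent. Together with interlacing, it shows that the quadratic form is $m_n+o_P(1)$.

The denominators have modulus at least $2$, so exchangeability gives $\mathbb E|m_n-1/(z-m_n)|\to0$. The map $m\mapsto1/(z-m)$ is a contraction on the closed lower half-plane. Its fixed point is $\int(z-x)^{-1}\mu_{\rm sc}(dx)$, which proves the claim. ∎

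### C.2 Proof of Proposition 4.1(b)

We add vertices one at a time. Each receives a diagonal correction that keeps the matrix below a moving barrier.

Let $B_k$ and $X_k$ be the restrictions to the first $k$ vertices, and let $\mathbb E_k$ be expectation given $X_k$. Let $\Omega_k$ be the event that (B.1) holds for the first $k$ coordinates of $b$, with the same normalization by $n$. It is determined by $X_k$. These events decrease, and $\mathbb P(\Omega_n)\to1$. We stop the construction when $\Omega_k$ first fails, and all sums below are stopped at that time. Take $n$ large enough that $\delta_n\le\varepsilon$.

**Construction.** Put
$$\zeta=\frac{1+2\varepsilon}{\sigma n},\qquad z_k=\sigma+k\zeta,\qquad\eta=(d/n)^{1/4}.$$
Suppose $W_k=\operatorname{diag}(w_1,\dots,w_k)$ has been chosen so that $z_kI-B_k+W_k\succ0$. Define

$$G_k=(z_kI-B_k+W_k)^{-1},\qquad G_k'=(z_{k+1}I-B_k+W_k)^{-1}.$$

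These matrices commute, and $G_k-G_k'=\zeta G_kG_k'\succeq\zeta(G_k')^2$. With $b_k=(B_{j,k+1})_{j\le k}$, set

$$v_k=\begin{pmatrix}G_k'b_k\\1\end{pmatrix},\qquad y_k=X_{k+1}^{\mathsf T}v_k=x_{k+1}+X_k^{\mathsf T}G_k'b_k,$$

$$s_k=\sigma+\eta\big(\|v_k\|^2+\|y_k\|^2/d\big),\qquad w_{k+1}=s_k-z_{k+1}+b_k^{\mathsf T}G_k'b_k.$$

The Schur complement of the new vertex is $s_k>0$. Positive definiteness is therefore preserved, and

$$G_{k+1}=(G_k'\oplus0)+v_kv_k^{\mathsf T}/s_k. \tag{C.1}$$

**Two potentials.** We track $\operatorname{tr}G_k$ and $Q_k=X_k^{\mathsf T}G_kX_k/n$. Since $g$ has no linear component, $\mathbb E_k[b_kx_{k+1}^{\mathsf T}]=0$. Hence (B.1) gives

$$\mathbb E_k\|v_k\|^2\le1+\frac{1+\varepsilon}{n}\|G_k'\|_F^2,\qquad\mathbb E_k[y_ky_k^{\mathsf T}]\preceq I+\frac{1+\varepsilon}{n}X_k^{\mathsf T}(G_k')^2X_k. \tag{C.2}$$

Let $m_k$ and $\mathcal M_k$ be the martingales obtained by centering the increments $\|v_j\|^2/s_j$ and $y_jy_j^{\mathsf T}/(ns_j)$, for $j<k$. From (C.1), (C.2) and $s_j\ge\sigma$,

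$$0\le\operatorname{tr}G_k\le\frac k\sigma-\frac{\varepsilon}{\sigma n}\sum_{j<k}\|G_j'\|_F^2+m_k, \tag{C.3}$$

$$0\preceq Q_k\preceq\frac{k}{\sigma n}I-\frac{\varepsilon}{\sigma n^2}\sum_{j<k}X_j^{\mathsf T}(G_j')^2X_j+\mathcal M_k. \tag{C.4}$$

The choice of $s_j$ bounds the two increments by $1/\eta$ and, in Frobenius norm, by $d/(\eta n)$. Thus

$$\mathbb Em_k^2\le n/\eta^2=o(n^2),\qquad\mathbb E\|\mathcal M_k\|_F^2\le d^2/(\eta^2n)=o(d). \tag{C.5}$$

Take expectations in (C.3) and in the trace of (C.4), and use (C.2) again. This yields

$$\mathbb E\sum_k\Big(\frac{\|G_k'\|_F^2}{n}+\|v_k\|^2+\frac{\|y_k\|^2}{d}\Big)\le Cn. \tag{C.6}$$

**The corrections are small.** By (C.3), $\operatorname{tr}G_k'\le k/\sigma+m_k$. Therefore

$$(w_{k+1})_+\le\eta\Big(\|v_k\|^2+\frac{\|y_k\|^2}{d}\Big)+\Big|b_k^{\mathsf T}G_k'b_k-\frac{\operatorname{tr}G_k'}{n}\Big|+\frac{|m_k|}{n}.$$

Equations (B.1), (C.5) and (C.6) give $\mathbb E\sum_k(w_k)_+=o(n)$.

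On $\Omega_n$, let $W=\operatorname{diag}((w_k)_+)$. Since $z_n=z$, we have $zI-B+W\succeq G_n^{-1}\succ0$, which is the first inequality. For the second, expand $(I-\sigma G_nS)^{\mathsf T}G_n^{-1}(I-\sigma G_nS)\succeq0$ and apply (C.4):

$$G_n^{-1}\succeq2\sigma S-\frac{\sigma^2}{n}XQ_nX^{\mathsf T}\succeq\sigma S-\Delta,\qquad\Delta:=\frac{\sigma^2}{n}X\mathcal M_nX^{\mathsf T}.$$

Here $\|\Delta\|_F\le\sigma^2\|S\|_{\rm op}\|\mathcal M_n\|_F=o_P(\sqrt d)$. The argument is unchanged when $g$ is replaced by $-g$. ∎

### C.3 The reweighted matrix

**Lemma C.1.** *The empirical spectral distribution of $A_*$ converges to $\mu_{\rm sc}$ in probability. Moreover,*
$$\mathbb E\langle X,A_*X\rangle=(\sqrt\lambda+o(1))nd,\qquad\mathbb E\|A_*X\|_F^2\le(1+\lambda+o(1))nd. \tag{C.7}$$

**Proof.** Apply Proposition 4.1(b) to $\pm B$ with $\sigma=1$ and $\varepsilon=1/4$. Together with (6) and $\mathbb P(\Omega)\to1$, this gives $\operatorname{tr}W_*=o_P(n)$.

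By (6), $\bar A$ differs from $B$ by a matrix of rank $o(n)$ and a vanishing shift. It therefore has the same limiting spectrum. For fixed $\delta>0$, only $o_P(n)$ diagonal entries of $T$ are below $1-\delta$. Hence $A_*-\bar A$ is the sum of a matrix of rank $o_P(n)$ and a matrix of Frobenius norm at most $2\delta\|\bar A\|_F$. Since $\mathbb E\|\bar A\|_F^2\le n$, interlacing and the Hoffman–Wielandt inequality prove the first claim.

Given $u_i$, the vectors $\bar A_{ij}x_j$, $j\ne i$, are independent. Each has mean $\mu_1x_i/\sqrt D$ and mean squared norm $(1-p)d/n$. Thus (C.7) holds with $\bar A$ in place of $A_*$.

Every row of $X$ has squared norm $d$, and $T\bar A=A_*T^{-1}$. Consequently,

$$\|T\bar AX-A_*X\|_F^2\le C_0d\operatorname{tr}W_*,\qquad\|(I-T)X\|_F^2\le d\operatorname{tr}W_*/C_0.$$

So, on an event of probability tending to one,
$$\|A_*X\|_F\le\|\bar AX\|_F+o(\sqrt{nd}),\qquad|\langle X,(A_*-\bar A)X\rangle|\le o(\sqrt{nd})\big(\|\bar AX\|_F+\sqrt{nd}\big).$$
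The complementary event contributes $o(nd)$ to the expectations in (C.7), by $\|A_*\|_{\rm op}\le C_0$ and Cauchy–Schwarz. ∎

## Appendix D. Proof of Proposition 4.2

### D.1 Smoothing the points

Realize the $u_i$ as the directions of the rows of a standard Gaussian matrix $Y\in\mathbb R^{n\times d}$. Let $Z'$ be an independent copy of $Y$. For fixed $\varepsilon\in(0,1/2)$, define

$$V=\sqrt{1-\varepsilon}\,Y+\sqrt\varepsilon\,Z',\qquad Z=\sqrt\varepsilon\,Y-\sqrt{1-\varepsilon}\,Z'.$$

Then $V$ and $Z$ are independent standard Gaussian matrices, and they determine $Y$. Also

$$\mathbb E\|X-Y\|_F^2\le Cn,\qquad\mathbb E\|X-V\|_F^2\le(C\varepsilon+o(1))nd. \tag{D.1}$$

In this appendix, $C$ does not depend on $\varepsilon$.

**Lemma D.1.** $\operatorname{Ent}(A\mid V)\le(\lambda\varepsilon/2+o(1))nd$.

**Proof.** Let $\tau$ be the cosine of the angle between the first two rows of $V$, and let $\beta=\sqrt{1-2\varepsilon}<1-\varepsilon$. The row norms of $Y$ and the matrix $Z'$ are independent of $A$. Conditionally on $A_{12}=1$, we therefore have
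$$\tau\ge(1-\varepsilon-o_P(1))r-O_P(d^{-1/2}).$$
Since $r\sqrt d\to\infty$, it follows that $\mathbb P(\tau<\beta r\mid A_{12}=1)\to0$.

Unconditionally, $\tau$ has the law of $t$. Thus $p':=\mathbb P(\tau\ge\beta r)$ satisfies $p\le p'\le p^{\beta^2-o(1)}$. Predict $A_{12}=1$ with probability

$$\pi=\frac p2\Big(1+\frac{\mathbf 1\{\tau\ge\beta r\}}{p'}\Big).$$

We have $\mathbb E\pi=p$ and $\pi\le3/4$. Conditional entropy is at most the logarithmic loss of this prediction, so

$$\operatorname{Ent}(A_{12}\mid V)\le p\log\frac{2p'}{p}+o(p)\log\frac2p+4p\le(2\varepsilon+o(1))pL.$$

Sum over pairs, using $n^2pL=\lambda_nnd/2$. ∎

### D.2 The score is nearly linear

Let $\mathcal D=(A,M,R)$, with $(M,R)$ as in Proposition 4.2. Given $\mathcal D$, the law of $V$ is a Gaussian convolution. It has a smooth positive density, whose score is

$$\Xi=-\frac{\mathbb E[Z'\mid V,\mathcal D]}{\sqrt\varepsilon}=-V+\bar N,\qquad\bar N:=\sqrt{\frac{1-\varepsilon}{\varepsilon}}\;\mathbb E[Z\mid V,\mathcal D].$$

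The second equality uses $Z'=\sqrt\varepsilon V-\sqrt{1-\varepsilon}Z$.

**Lemma D.2.** $\mathbb E\|\Xi+HX\|_F^2\le(C\sqrt\varepsilon+o(1))nd$.

**Proof.** We compare $\bar N$ with
$$N:=(I-H)V=(\sqrt\lambda A_*-\lambda I)V.$$

First, $I(Z;\mathcal D\mid V)=\operatorname{Ent}(\mathcal D\mid V)\le\operatorname{Ent}(A\mid V)+o(nd)$. Apply (A.3) conditionally on $V$ and use Lemma D.1:

$$\mathbb E\|\bar N\|_F^2\le\big((1-\varepsilon)\lambda+o(1)\big)nd. \tag{D.2}$$

Second, $Z'$ is independent of $(Y,A_*)$, and $\operatorname{tr}A_*=0$. Hence
$$\mathbb E\langle Z,A_*V\rangle=\sqrt{\varepsilon(1-\varepsilon)}\,\mathbb E\langle Y,A_*Y\rangle.$$
Also $\mathbb E\langle Z,V\rangle=0$, and $N$ is a function of $(V,\mathcal D)$. By (C.7) and (D.1),

$$\mathbb E\langle\bar N,N\rangle=\big((1-\varepsilon)\lambda+o(1)\big)nd. \tag{D.3}$$

Third, (C.7) gives
$$\mathbb E\|(\sqrt\lambda A_*-\lambda I)X\|_F^2\le\lambda\big(1+\lambda-2\lambda+\lambda+o(1)\big)nd.$$
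Since $A_*$ is bounded, (D.1) implies

$$\mathbb E\|N\|_F^2\le(\lambda+C\sqrt\varepsilon+o(1))nd. \tag{D.4}$$

Combining (D.2)–(D.4), we get $\mathbb E\|\bar N-N\|_F^2\le(C\sqrt\varepsilon+o(1))nd$. Finally, $\bar N-N=\Xi+HV$, and (D.1) lets us replace $HV$ by $HX$. ∎

### D.3 Conclusion

The matrix $Z'$ is independent of $(Y,M,R)$, so

$$-\mathbb E\langle\Xi,MVR\rangle=\frac{\mathbb E\langle Z',MVR\rangle}{\sqrt\varepsilon}=\mathbb E\langle Z',MZ'R\rangle=\mathbb E[\operatorname{tr}M\operatorname{tr}R].$$

By Lemma D.2, (D.1) and Cauchy–Schwarz, the left side differs from $\mathbb E\langle HX,MXR\rangle$ by at most $(C\varepsilon^{1/4}+o(1))nd$. Neither expectation in (8) depends on $\varepsilon$. Letting $n\to\infty$ and then $\varepsilon\to0$ proves the proposition. ∎

## Appendix E. Proofs of the main results

### E.1 Proof of Theorem 3.1

Fix $\delta>0$ and let $K=|H|+\delta I$. The spectrum of $A_*$ is bounded, and $h\ge0$ on $[-2,2]$. Lemma C.1 therefore gives

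$$\frac{1}{2n}\mathbb E\log\det K\to\frac12\int\log(h+\delta)\,d\mu_{\rm sc}=:\mathsf I_\delta.$$

By (A.2) and monotone convergence, $\mathsf I_\delta\to\mathsf I(\lambda)$ as $\delta\to0$.

Apply (8) with $R=I$, first with $M=\operatorname{sgn}(H)$ and then with $M=K^{-1}H$. Both have trace at most $n$, so

$$\mathbb E\langle X,KX\rangle\le(1+\delta+o(1))nd,\qquad\mathbb E\langle HX,K^{-1}HX\rangle\le(1+o(1))nd. \tag{E.1}$$

For the lower bound, (A.4), (D.1) and (E.1) yield
$$\operatorname{Ent}(A)=I(Y;A)\ge(\mathsf I_\delta-\delta/2-o(1))nd.$$

For the upper bound, write $\operatorname{Ent}(A)=I(V;A)+\operatorname{Ent}(A\mid V)$. Apply (A.5) to the first term, with Lemma D.2 for $\mathcal D=A$ and (E.1). Apply Lemma D.1 to the second. This gives
$$\operatorname{Ent}(A)\le\big(\mathsf I_\delta+C\varepsilon^{1/4}/\delta+\lambda\varepsilon/2+o(1)\big)nd.$$
Let $n\to\infty$, then $\varepsilon\to0$, then $\delta\to0$. ∎

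### E.2 The mass of $X$ near the eigenvalue $\theta$

Call a continuous function $\chi:\mathbb R\to[0,1]$ a *cutoff* if it equals $1$ near $\theta$. Then $\varphi=(1-\chi)/h$, extended by zero at $\theta$, is bounded and continuous. Put $c_\chi=1-\int\varphi\,d\mu_{\rm sc}$.

By (A.2), $c_\chi\in[q,1]$, and $c_\chi\to q$ as the support of $\chi$ shrinks to $\{\theta\}$. We abbreviate $\chi_*=\chi(A_*)$ and $\varphi_*=\varphi(A_*)$, so that $H\varphi_*=I-\chi_*$.

**Lemma E.1.** *For every cutoff, $\mathbb E\|X^{\mathsf T}\chi_*X/n-c_\chi I\|_F^2=o(d)$.*

**Proof.** Let $E=X^{\mathsf T}(I-\chi_*)X/n-(1-c_\chi)I$. On $\Omega$ we have $\|E\|_{\rm op}\le3$.

For $\delta\in(0,1)$, fix a $\delta$-net, in operator norm, of the ball of radius $3$. On $\Omega$, let $R$ be a point of the net nearest to $E$; elsewhere let $R=0$. Then $R$ takes at most $(C/\delta)^{d^2}=e^{o(nd)}$ values.

Equation (8) with $M=\varphi_*$, together with Lemma C.1, gives $\mathbb E\operatorname{tr}(ER)=o(d)$. Hence $\mathbb E\|E\|_F^2\mathbf 1_\Omega\le3\delta d+o(d)$. Let $\delta\to0$ and use (A.1). ∎

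### E.3 Proof of Theorem 3.2

Let $\Sigma=\mathbb E[S\mathbf 1_\Omega\mid A]$. Then $0\preceq\Sigma\preceq2I$ and $\operatorname{tr}\Sigma\le d$. By (3) and (A.1),

$$\mathrm{MMSE}_n=1-\mathbb E\|\Sigma\|_F^2/d+o(1).$$

Fix a cutoff, and apply (8) with $R=I$ and $M=\varphi_*\Sigma(I+\chi_*)$. Since $|\operatorname{tr}M|\le Cd=o(n)$, we obtain

$$\mathbb E\operatorname{tr}\big[(I-\chi_*)\Sigma(I+\chi_*)S\big]=o(d).$$

By (A.1), we may replace $S$ by $S\mathbf 1_\Omega$. Conditioning on $A$ then replaces it by $\Sigma$. The cross terms cancel, leaving

$$\mathbb E\|\Sigma\|_F^2=\mathbb E\|\chi_*^{1/2}\Sigma\chi_*^{1/2}\|_F^2+o(d).$$

Jensen's inequality and Lemma E.1 give

$$\mathbb E\|\chi_*^{1/2}\Sigma\chi_*^{1/2}\|_F^2\le\mathbb E\|\chi_*^{1/2}S\chi_*^{1/2}\|_F^2=\mathbb E\|X^{\mathsf T}\chi_*X/n\|_F^2=c_\chi^2d+o(d).$$

Shrinking the cutoff completes the proof. ∎

### E.4 Proof of Theorem 3.3

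By Theorem 3.2, only the upper bound is needed. It follows from (A.1) when $q=0$, so assume $\lambda>1$.

**A feasible point.** Fix $\delta\in(0,\theta-2)$ and a cutoff $\chi$ supported in $[\theta-\delta,\theta+\delta]$. Let $F=\chi_*X/\sqrt{qn}$. The function $\chi^2$ is a cutoff that vanishes on $[-2,2]$, so $c_{\chi^2}=q$. By Lemma E.1 and the choice of $\chi$,

$$\mathbb E\|F^{\mathsf T}F-I\|_F^2=o(d),\qquad\|F\|_F^2\le d/q,\qquad\langle F,A_*F\rangle\ge(\theta-\delta)\|F\|_F^2. \tag{E.2}$$

Let $J$ be the set of rows of $F$ with squared norm above $\Lambda d/n$, and let $\Pi_J$ be the coordinate projection onto $J$. Then $|J|\le n/(q\Lambda)$.

The set $J$ takes at most $2^n=e^{o(nd)}$ values. So (8) applies with $R=I$ and $M=\varphi_*\Pi_J(I-\chi_*)$, and gives

$$\mathbb E\|\Pi_J(I-\chi_*)X\|_F^2\le d\,\|\varphi\|_\infty\,\mathbb E|J|+o(nd).$$

Since $\|\Pi_JX\|_F^2=d|J|$, it follows that
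$$\mathbb E\|\Pi_JF\|_F^2\le C_\chi d/\Lambda+o(d),$$
where $C_\chi$ does not depend on $\Lambda$.

Obtain $\tilde F$ from $(I-\Pi_J)F$ by clipping its singular values at $1$. Clipping multiplies on the right by a contraction, so it does not increase row norms. It is also the Frobenius projection onto the operator-norm unit ball, and hence is nonexpansive. Therefore

$$\|\tilde F-F\|_F\le\|\Pi_JF\|_F+\|F^{\mathsf T}F-I\|_F.$$

With $T$ as in (7), the matrix $P=T\tilde F\tilde F^{\mathsf T}T$ is feasible for (5), and $\langle\bar A,P\rangle=\langle\tilde F,A_*\tilde F\rangle$. By (E.2) and $\|A_*\|_{\rm op}\le C_0$, there is a random $\mathcal E\ge0$ such that

$$\langle\bar A,\hat P_\Lambda\rangle\ge(\theta-\delta)d-\mathcal E,\qquad\mathbb E\mathcal E\le\big(C_\chi\Lambda^{-1/2}+o(1)\big)d. \tag{E.3}$$

**Correlation of the optimizer.** Fix $\sigma\in(1,\sqrt\lambda)$ and $\varepsilon>0$, and take $z,W,\Delta$ from Proposition 4.1(b). Every feasible $P$ satisfies
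$$\langle W,P\rangle\le\frac{\Lambda d}{n}\operatorname{tr}W,\qquad\langle\Delta,P\rangle\le\sqrt d\,\|\Delta\|_F.$$
Both bounds are $o_P(d)$. By (6),

$$\langle\bar A,\hat P_\Lambda\rangle\le zd+(a_n-\sigma)\langle S,\hat P_\Lambda\rangle+o_P(d).$$

Combine this with (E.3), using $\langle S,\hat P_\Lambda\rangle\ge0$ on the exceptional event:

$$\liminf_{n\to\infty}\frac1d\mathbb E\langle S,\hat P_\Lambda\rangle\ge\frac{\theta-\delta-z-C_\chi\Lambda^{-1/2}}{\sqrt\lambda-\sigma}.$$

Let $\Lambda\to\infty$, and then $\delta,\varepsilon\to0$. The right side tends to $1-1/(\sigma\sqrt\lambda)$. Letting $\sigma\uparrow\sqrt\lambda$ yields

$$\liminf_{\Lambda\to\infty}\liminf_{n\to\infty}\frac1d\mathbb E\langle S,\hat P_\Lambda\rangle\ge q. \tag{E.4}$$

Finally, $\|\hat P_\Lambda\|_F^2\le d$, so
$$\|S-q\hat P_\Lambda\|_F^2\le\|S\|_F^2-2q\langle S,\hat P_\Lambda\rangle+q^2d.$$
Equations (A.1) and (E.4) finish the proof. ∎

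### E.5 Proof of Corollary 3.1

Pass to a subsequence along which $\lambda_n\to\lambda\in[0,\infty]$. If $0<\lambda<\infty$, then $np\asymp d/L\to\infty$ and Theorem 3.3 applies.

For fixed $(p,d)$, the error (2) is nonincreasing in the number of vertices. Given $\lambda'\in(0,\infty)$, the model with $n'=\lceil\lambda'd/(2pL)\rceil$ vertices satisfies Assumption 3.1 with limit $\lambda'$.

If $\lambda=0$, comparison with $\lambda'=1$ gives $\mathrm{MMSE}_n\to1$. If $\lambda=\infty$, comparison with arbitrarily large $\lambda'$ gives $\mathrm{MMSE}_n\to0$. ∎
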